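\documentclass[11pt, twoside, letterpaper]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[british]{babel}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{ex}[thm]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathscr{O}}
\newcommand{\cD}{\mathscr{D}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cV}{\mathscr{V}}
\newcommand{\NE}{\overline{\mathrm{NE}}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\mult}{mult}

\numberwithin{equation}{section}

\begin{document}
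\title[Non-emptiness of moduli spaces of sheaves on threefolds]{Non-emptiness of moduli spaces \\ of sheaves on threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the asymptotic existence problem for slope-stable sheaves on complex projective threefolds. Given any smooth projective threefold and any polarisation, the differences $\gamma-D^2$ of a pseudoeffective curve class and the square of a divisor class of degree zero form a convex cone. The discriminant of every semistable sheaf lies in the closure of this cone. Conversely, in each rank $r\ge 2$, all Chern classes whose discriminant lies deep inside the cone and whose Euler characteristic obeys a quadratic upper bound belong to stable sheaves. As a consequence, we find all linear Bogomolov inequalities in dimension three. We also show that on Fano threefolds the same cone governs stable vector bundles of sufficiently high rank, whereas flops impose further conditions on vector bundles.
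\end{abstract}
\maketitle

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}
The first question to ask about a moduli space of sheaves is whether it has any points. This amounts to deciding which Chern classes are carried by stable sheaves. The problem is a classical one in Algebraic Geometry, and through the Kobayashi--Hitchin correspondence it also arises in gauge theory and in the construction of string vacua.

An exact list of these Chern classes is known only for special varieties. What one can hope for in general is an answer for large values of the discriminant
\[\Delta=2rc_2-(r-1)c_1^2,\]
where $r\geq 2$ denotes the rank. On surfaces such an answer has long been available:

(i) Every semistable sheaf satisfies the Bogomolov inequality $\Delta\ge0$, see \cite{Bog79}.

(ii) Asymptotically, there is no other obstruction. If rank and determinant are fixed and $\Delta$ is sufficiently large, then stable sheaves exist. This goes back to work of Maruyama \cite{Mar78}, Taubes \cite{Tau84}, Gieseker \cite{Gie88}, and others; see \cite[Chap.~5]{HL}.

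(iii) The sheaves in (ii) may be taken to be locally free.

On a threefold $X$ the discriminant is a curve class, which can tend to infinity in many directions as soon as the Picard number exceeds one. Here, much less has been established:

(i) The Bogomolov inequality $\Delta\cdot H\ge 0$ confines $\Delta$ to a half-space. Further inequalities result from the work of Miyaoka \cite{Miy87} and Langer \cite{Lan04}, and Pavel, Ross, and Toma \cite{PRT25} have conjectured that Hodge--Riemann relations always give rise to inequalities of this type. None of this tells us when the list of inequalities is complete.

(ii) Existence theorems with prescribed Chern classes concern particular varieties, most notably $\PP^3$, see \cite{Har80, MR85}. Maruyama's general construction \cite{Mar78} makes $c_2\cdot H$ large, but does not prescribe the class $c_2$. Even the conjectural criterion of Douglas, Reinbacher, and Yau \cite{DRY06} for Calabi--Yau threefolds addresses only discriminants which, up to a fixed correction term, are squares of ample classes.

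(iii) The answer has to depend on the polarisation, and it cannot simply be the cone of effective curves. Indeed, for a line bundle $L$ of degree zero the bundle $L\oplus L^{-1}$ is semistable, and its discriminant $-4c_1(L)^2$ need not be pseudoeffective.

\subsection{Main results}
We determine the possible directions on every smooth projective threefold. It turns out that effective curves and a single square as in (iii) account for all of them.

By a \emph{polarisation} we mean a class $\alpha$ in the interior of the movable cone in $N_1=N_1(X)_\R$. For example, $\alpha$ may be the square of an ample class or of a K\"ahler class. Stability always refers to the slope $c_1\cdot\alpha/\rk$. We write $\alpha^\perp\subset N^1=N^1(X)_\R$ for the hyperplane of divisor classes of degree zero, and we define the \emph{discriminant cone} of $(X,\alpha)$ as
\[\cD_\alpha:=\bigl\{\gamma-D^2 \bigm| \gamma\in\NE(X),\ D\in\alpha^\perp\bigr\}\subset N_1 .\]
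Let $N_1(X)_\Z\subset N_1$ be the lattice of classes of integral $1$-cycles, and fix norms on $N^1$ and $N_1$. We say that a closed cone $\cK$ is \emph{strictly contained} in another cone if $\cK\setminus\{0\}$ lies in the interior of the latter.

\begin{mainthm}
Let $X$ be a smooth complex projective threefold, and let $\alpha$ be a polarisation on $X$.
\begin{enumerate}
\item The set $\cD_\alpha$ is a convex cone with non-empty interior. It is closed if $\alpha$ is the product of two real ample classes.
\item The discriminant of every $\alpha$-semistable torsion-free sheaf lies in the closure of $\cD_\alpha$.
\item Fix an integer $r\ge2$, a line bundle $\Lambda$, and a closed cone $\cK$ strictly contained in $\cD_\alpha$. Then, there exists $\varepsilon>0$ with the following property. If $c_2\in N_1(X)_\Z$ and $\chi\in\Z$ are such that $\Delta:=2rc_2-(r-1)\Lambda^2$ satisfies
\[\Delta\in\cK,\qquad \|\Delta\|\ge \varepsilon^{-1},\qquad \chi\le\varepsilon\|\Delta\|^2,\]
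then there is an $\alpha$-stable torsion-free sheaf $E$ of rank $r$ with $\det E\cong\Lambda$, $c_2(E)=c_2$ in $N_1$, and $\chi(E)=\chi$.
\end{enumerate}
\end{mainthm}

By Riemann--Roch, prescribing $\chi$ is the same as prescribing $c_3$. A quadratic bound on this invariant is what one expects from the case of $\PP^3$, cf.~\cite[Thm.~8.2]{Har80}. Since Gieseker-semistability lies between slope-stability and slope-semistability, for $\alpha=H^2$ the theorem gives asymptotically matching criteria for emptiness and non-emptiness of Gieseker--Maruyama moduli spaces. As in the case of surfaces, it does not decide existence for classes of small discriminant, and it also leaves out the classes close to the boundary of the cone.

Note that $\cD_\alpha$ depends neither on the rank nor on the determinant. Passing to the dual cone, we obtain the complete list of inequalities asked for above. It shows that on threefolds, for nef divisor classes, a Bogomolov inequality is equivalent to a Hodge index inequality, in line with the expectation of \cite{PRT25}.

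\begin{cor}[Classification of Bogomolov inequalities]\label{cor:inequalities}
Let $X$, $\alpha$, $r$, and $\Lambda$ be as above. For a class $B\in N^1$ the following are equivalent:
\begin{enumerate}
\item[(i)] $\Delta(E)\cdot B\ge0$ for all $\alpha$-semistable torsion-free sheaves $E$.
\item[(ii)] $\Delta(E)\cdot B$ is bounded below on the set of $\alpha$-stable torsion-free sheaves of rank $r$ and determinant $\Lambda$.
\item[(iii)] $B$ is nef, and $B\cdot D^2\le0$ for all $D\in\alpha^\perp$.
\end{enumerate}
\end{cor}

In general, infinitely many of these inequalities are needed. On $\PP^1\times\PP^1\times\PP^1$, for instance, they combine to a quadratic condition on $\Delta$, see Example~\ref{ex:product}.

For vector bundles we obtain a full asymptotic answer for $c_2$ only under additional hypotheses. Let $\rho$ be the Picard number of $X$. Let $\cM(X)\subset\NE(X)$ be the convex cone generated by the classes $\iota_*c_1(A)$, where $\iota\colon S\hookrightarrow X$ is a prime divisor and $A$ is a globally generated line bundle on $S$. Consider the open cone
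\[\cV_\alpha:=\bigl\{\gamma-D^2\bigm| \gamma\in\operatorname{int}\cM(X),\ D\in\alpha^\perp\bigr\}.\]

\begin{thm}[Stable vector bundles with prescribed second Chern class]\label{thm:bundles}
Let $X$, $\alpha$, and $\Lambda$ be as above, let $r\ge\rho+2$, and let $\cK$ be a closed cone strictly contained in $\cV_\alpha$. Then, every $c_2\in N_1(X)_\Z$ for which $2rc_2-(r-1)\Lambda^2$ lies in $\cK$ and has sufficiently large norm is the second Chern class of an $\alpha$-stable vector bundle of rank $r$ and determinant $\Lambda$. If $X$ is Fano, then $\cV_\alpha$ is the interior of $\cD_\alpha$.
\end{thm}

Some restriction of this kind is unavoidable. In the presence of a flop, there can be an open cone of discriminants for which stable sheaves exist but none of them is locally free, see Proposition~\ref{prop:flop}. Finally, Example~\ref{ex:quadric} shows that the analogue of $\cD_\alpha$ is too small in dimension four.

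\subsection{Methods employed in the proof}
Part (1) says that, modulo pseudoeffective classes, a sum of two squares can be replaced by one square. We derive this from the Hodge Index Theorem by a separation argument of the kind familiar from the convexity theory of pairs of quadratic forms, cf.~\cite{Din41}. This is the reason why rank two already suffices to fill the cone.

For part (2) we move the polarisation along a segment of curve classes until we reach a class for which the Bogomolov inequality is known, and we argue by induction on the rank if the sheaf becomes unstable on the way. Varying curve classes rather than divisors, and controlling the destabilising subsheaves by Hodge index and Bogomolov inequalities, is the technique of Greb and Toma \cite[Sect.~6]{GT17}; a similar induction is used by Langer in \cite{Lan22}. For a rational ample class $B$, the implication (iii)$\,\Rightarrow\,$(i) of Corollary~\ref{cor:inequalities} can also be deduced from the higher-dimensional form of Bogomolov's instability theorem, for which we refer to \cite{Miy87, Lan04} and, for singular varieties, to \cite[Sect.~5.1]{Lan26}. The main new assertions are therefore parts (1) and (3).

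The sheaves in part (3) are obtained by elementary transformations in the sense of Maruyama, cf.~\cite[Sect.~5.2]{HL}. We start from a sum of line bundles whose first Chern classes have size $O(m)$ but bounded degree. The point is to make this sum stable while changing its discriminant by $O(m)$ only, which is negligible compared to $m^2$. We do so by a single transformation along a surface that is independent of $m$, and we check stability by comparing orders of vanishing at one point. The remaining, pseudoeffective part of the discriminant is then added by a transformation along a one-dimensional subscheme of large arithmetic genus.

\subsection{Outline of the paper}
Section~\ref{sect:prelim} fixes the notation and lists the results that we quote. Convexity of the discriminant cone and the Bogomolov inequalities are established in Section~\ref{sect:cone}. In Section~\ref{sect:construction} we construct stable sheaves and finish the proof of the Main Theorem. Vector bundles are treated in Section~\ref{sect:bundles}, and Section~\ref{sect:examples} contains two examples.

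\section{Preliminaries}\label{sect:prelim}
Throughout, $X$ is a smooth connected projective threefold over $\mathbb{C}$, and $H$ is a fixed very ample divisor on $X$. Line bundles and their classes in $N^1$ are denoted by the same symbol.

\subsection{Semistability with respect to curve classes}
The cone $\NE(X)$ is dual to the nef cone. A class $\beta\in N_1$ is \emph{movable} if it is non-negative on all effective divisors; by \cite{BDPP} this agrees with the definition in terms of covering families of curves. Products of two nef classes are movable, and every non-zero movable class is positive on $H$. If $\alpha$ is a polarisation, then $\alpha-cH^2$ is movable for some $c>0$; that is,
\begin{equation}\label{eq:interior}
\alpha\cdot P\ge c\,H^2\cdot P\qquad\text{for all effective divisors }P.
\end{equation}

Let $\beta$ be movable. The slope of a torsion-free sheaf $E\ne0$ is $\mu_\beta(E):=c_1(E)\cdot\beta/\rk E$. We call $E$ \emph{$\beta$-semistable} if $\mu_\beta(F)\le\mu_\beta(E)$ for all subsheaves $F$ with $0<\rk F<\rk E$, and \emph{$\beta$-stable} if these inequalities are strict. Both properties are unaffected by changing $E$ in codimension two. Every torsion-free sheaf has a Harder--Narasimhan filtration with respect to $\beta$, whose factors are torsion-free and $\beta$-semistable of strictly decreasing slopes, see \cite{CP11} and \cite[Sect.~2]{GKP16}.

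We will use the following uniform bound. Choose an embedding $E\subset\cO_X(m_EH)^{\oplus N}$. A subsheaf $F\subset E$ of rank $s>0$ projects injectively to a sum of $s$ of the factors, so $sm_EH-c_1(F)$ is effective. Hence,
\begin{equation}\label{eq:slopebound}
\mu_\beta(F)\le m_E\,\beta\cdot H\qquad\text{for all movable classes }\beta.
\end{equation}

\subsection{Hodge index and Bogomolov inequalities}
For a real ample class $B$, the quadratic form $x\mapsto B\cdot x^2$ on $N^1$ has signature $(1,\rho-1)$. By continuity, for nef $B$ it is not positive definite on any two-dimensional subspace, and
\begin{equation}\label{eq:hodge}
(B\cdot A^2)(B\cdot x^2)\le(B\cdot A\cdot x)^2
\end{equation}
holds for all nef classes $A,B$ and all $x\in N^1$. We refer to these statements as the Hodge Index Theorem.

The discriminant of a torsion-free sheaf $E$ of rank $r$ is
\[\Delta(E)=2rc_2(E)-(r-1)c_1(E)^2=c_1(E)^2-2r\ch_2(E)\in N_1.\]
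It is invariant under twisting by line bundles. We need the following form of Bogomolov's theorem, see \cite{Miy87} or \cite[Thm.~3.2]{Lan04}.

\begin{prop}[Bogomolov inequality for two ample classes]\label{prop:classical}
Let $B$ be a rational ample class. If a torsion-free sheaf $E$ is semistable with respect to $B\cdot H$, then $\Delta(E)\cdot B\ge0$.
\end{prop}

Inequalities of this type extend to unstable sheaves at the cost of an error term, by a standard computation.

\begin{lemma}[Almost semistable sheaves]\label{lem:almost}
Let $B\in N^1$, let $\beta$ be movable, and let $\kappa\geq0$ be such that $B\cdot x^2\le\kappa(\beta\cdot x)^2$ for all $x\in N^1$. Let $E$ be torsion-free of rank $r$, and assume that
\begin{enumerate}
\item[(i)] $\mu_\beta(F)\le\mu_\beta(E)+\eta$ for all non-zero subsheaves $F\subset E$, and
\item[(ii)] the Harder--Narasimhan factors $E_i$ of $E$ with respect to $\beta$ satisfy $\Delta(E_i)\cdot B\ge0$.
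\end{enumerate}
Then, $\Delta(E)\cdot B\ge-\kappa r^4\eta^2$.
\end{lemma}
\begin{proof}
Set $r_i:=\rk E_i$ and $\xi_i:=c_1(E_i)/r_i-c_1(E)/r$. Additivity of the Chern character gives
\[\frac{\Delta(E)}{r}=\sum_i\frac{\Delta(E_i)}{r_i}-\sum_i r_i\xi_i^2 .\]
We have $\beta\cdot\xi_i\le\eta$ by (i), and $\sum r_i\xi_i=0$. Therefore, $|\beta\cdot\xi_i|\le r\eta$ and $B\cdot\xi_i^2\le\kappa r^2\eta^2$ for all $i$. Intersecting the identity above with $B$ and using (ii), we obtain the claim.
\end{proof}

\section{The discriminant cone}\label{sect:cone}
In this section we prove parts (1) and (2) of the Main Theorem.

\subsection{Convexity}
\begin{lemma}[Replacing two squares by one]\label{lem:squares}
For all $D_1,D_2\in N^1$ there is a linear combination $D$ of $D_1$ and $D_2$ such that $D^2-D_1^2-D_2^2\in\NE(X)$.
\end{lemma}
\begin{proof}
For $B\in N^1$ consider the symmetric $2\times2$-matrix $M_B:=(B\cdot D_i\cdot D_j)_{i,j}$. By the Hodge Index Theorem, the convex cone $\{M_B\mid B\text{ nef}\}$ does not meet the open convex cone of positive definite matrices. Separating the two cones by a hyperplane, we find a symmetric matrix $P\neq0$ such that
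\[\tr(PM_B)\le0\le\tr(PM)\]
for all nef $B$ and all positive definite $M$. The second inequality says that $P$ is positive semidefinite. After rescaling, its largest eigenvalue is one. Then, $\mathrm{Id}-P$ is positive semidefinite of rank at most one, and hence equal to $(x_ix_j)_{i,j}$ for some $x_1,x_2\in\R$. For $D:=x_1D_1+x_2D_2$ and every nef class $B$ we get
\[B\cdot(D^2-D_1^2-D_2^2)=-\tr(PM_B)\ge0 .\]
The assertion follows by duality.
\end{proof}

\begin{prop}[Basic properties of the discriminant cone]\label{prop:cone}
Let $\alpha$ be a polarisation.
\begin{enumerate}
\item[(i)] The set $\cD_\alpha$ is a convex cone. Its dual consists of the nef classes $B$ with $B\cdot D^2\le0$ for all $D\in\alpha^\perp$.
\item[(ii)] The interior of $\cD_\alpha$ is $\{\gamma-D^2\mid\gamma\in\operatorname{int}\NE(X),\ D\in\alpha^\perp\}$.
\item[(iii)] If $\alpha=A_1\cdot A_2$ for real ample classes $A_1,A_2$, then $\cD_\alpha$ is closed.
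\end{enumerate}
\end{prop}
\begin{proof}
Clearly, $\cD_\alpha$ is invariant under multiplication by non-negative scalars. Given $D_1,D_2\in\alpha^\perp$, the class $D$ of Lemma~\ref{lem:squares} lies in $\alpha^\perp$, and
\[(\gamma_1-D_1^2)+(\gamma_2-D_2^2)=\bigl(\gamma_1+\gamma_2+(D^2-D_1^2-D_2^2)\bigr)-D^2 .\]
Thus, $\cD_\alpha$ is convex. The description of the dual cone is immediate.

The set in (ii) is open and contained in $\cD_\alpha$. Conversely, if $u$ is an interior point of $\cD_\alpha$, then $u-\delta H^2=\gamma-D^2$ for some $\delta>0$, $\gamma\in\NE(X)$, and $D\in\alpha^\perp$. As $H^2$ is positive on non-zero nef classes, $\gamma+\delta H^2$ is an interior point of $\NE(X)$.

For (iii), consider a convergent sequence $\gamma_n-D_n^2$ in $\cD_\alpha$. The form $x\mapsto -A_1\cdot x^2$ is positive definite on $\alpha^\perp$, and $A_1$ is positive on $\NE(X)\setminus\{0\}$. Since $A_1\cdot\gamma_n-A_1\cdot D_n^2$ is bounded, both $(\gamma_n)$ and $(D_n)$ are bounded, and we may pass to convergent subsequences.
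\end{proof}

\subsection{Bogomolov inequalities via change of polarisation}
The next result is stated for arbitrary movable classes, as boundary classes will occur in Section~\ref{subsect:flop}.

\begin{thm}[From Hodge index to Bogomolov inequalities]\label{thm:bogomolov}
Let $\alpha\neq0$ be a movable class, and let $B$ be a real nef class such that $B\cdot D^2\le0$ for all $D\in\alpha^\perp$. Then, $\Delta(E)\cdot B\ge0$ for every $\alpha$-semistable torsion-free sheaf $E$.
\end{thm}
\begin{proof}
We may assume that $B\ne0$, and rescale $B$ and $\alpha$ so that $B\cdot H^2=\alpha\cdot H=1$. Let $r$ be the rank of $E$. The proof has three steps.

\subsubsection*{Step 1: sheaves that are semistable with respect to $B\cdot H$}
Assume that $E$ is such a sheaf. Choose rational ample classes $B_n\to B$ for which $B_n-B$ is ample. The classes $\beta_n':=(B_n-B)\cdot H$ are movable and tend to zero. By \eqref{eq:slopebound}, every non-zero subsheaf $F\subset E$ satisfies
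\[\mu_{B_n H}(F)-\mu_{B_n H}(E)\le m_E\,\beta'_n\cdot H-\mu_{\beta'_n}(E)=:\eta_n,\]
and $\eta_n\to0$. Owing to \eqref{eq:hodge} and Proposition~\ref{prop:classical}, we can apply Lemma~\ref{lem:almost} to $B_n$ and $B_n\cdot H$, with $\kappa=1/(B_n\cdot H^2)$. This gives $\Delta(E)\cdot B_n\ge-r^4\eta_n^2/(B_n\cdot H^2)$, and in the limit $\Delta(E)\cdot B\ge0$.

\subsubsection*{Step 2: an index inequality along a segment}
For $t\in[0,1]$ set
\[\beta_t:=(1-t)\,B\cdot H+t\,\alpha .\]
These are non-zero movable classes. We claim that
\begin{equation}\label{eq:segment}
B\cdot x^2\le\frac{(\beta_t\cdot x)^2}{1-t^2}\qquad\text{for all }x\in N^1\text{ and }0\le t<1 .
\end{equation}
Put $a:=\alpha\cdot x$ and $b:=B\cdot H\cdot x$. Since $x-aH\in\alpha^\perp$, our hypothesis gives $B\cdot x^2\le2ab-a^2$. Now \eqref{eq:segment} follows from the identity
\[\bigl(ta+(1-t)b\bigr)^2-(1-t^2)(2ab-a^2)=\bigl(a-(1-t)b\bigr)^2 .\]
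In particular, each pair $(\beta_t,B)$ again fulfils the hypothesis of the theorem.

\subsubsection*{Step 3: induction on the rank}
Keeping $B$ fixed, we assume that the theorem holds in ranks less than $r$ for all movable classes that fulfil its hypothesis. The set of those $t\in[0,1]$ for which $E$ is $\beta_t$-semistable is closed and contains $1$. Let $t_0$ be its minimum. If $t_0=0$, which is always the case for $r=1$, we conclude by Step 1.

Otherwise, take $0\le t<t_0$. Then, $E$ is $\beta_t$-unstable, so its Harder--Narasimhan factors $E_i$ have rank less than $r$, and by induction $\Delta(E_i)\cdot B\ge0$. We have
\[\beta_t=\frac{t}{t_0}\,\beta_{t_0}+\Bigl(1-\frac{t}{t_0}\Bigr)\beta_0 .\]
Hence, $\beta_{t_0}$-semistability and \eqref{eq:slopebound} yield a constant $C$, independent of $t$, such that $\mu_{\beta_t}(F)\le\mu_{\beta_t}(E)+C(t_0-t)$ for all non-zero $F\subset E$. From Lemma~\ref{lem:almost}, inequality \eqref{eq:segment}, and $1-t^2\ge t_0-t$ we obtain
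\[\Delta(E)\cdot B\ge-\frac{r^4C^2(t_0-t)^2}{1-t^2}\ge-r^4C^2(t_0-t).\]
Letting $t$ tend to $t_0$ completes the proof.
\end{proof}

Part (1) of the Main Theorem is contained in Proposition~\ref{prop:cone}. Theorem~\ref{thm:bogomolov} says that the discriminant of an $\alpha$-semistable sheaf lies in the double dual of $\cD_\alpha$. By convexity, this double dual is the closure of $\cD_\alpha$, and part (2) follows.

\section{Construction of stable sheaves}\label{sect:construction}
From now on, $\alpha$ is a polarisation. We write $\mu=\mu_\alpha$ and $\deg F=c_1(F)\cdot\alpha$. The two summands of a class $\gamma-D^2$ will be realised separately: the square in Section~\ref{subsect:stabilise}, and the curve class in Section~\ref{subsect:curves}.

\subsection{Stabilising a sum of line bundles}\label{subsect:stabilise}
We begin with a stability criterion. Its constants depend on the degrees of the line bundles involved, but not on their classes.

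\begin{lemma}[Subsheaves of an elementary transformation]\label{lem:pluecker}
Let $S\in|dH|$ be a smooth surface, $x\in S$ a point, and $\sigma:=\alpha\cdot S$. Let $N\ge d\sigma/c$ be an integer, with $c$ as in \eqref{eq:interior}. Let $L_1,\dots,L_r$ be line bundles on $X$ with $\deg L_i\le a$, let $Q$ be a line bundle on $S$, and let
\[\varphi=(\varphi_1,\dots,\varphi_r)\colon V:=L_1\oplus\dots\oplus L_r\longrightarrow Q\]
be a morphism whose components $\varphi_i\in H^0(S,Q\otimes L_i^{-1})$ satisfy $\mult_x\varphi_i=(i-1)N$. Then, every subsheaf $F\subset\ker\varphi$ of rank $s>0$ has degree at most $sa-\sigma$.
\end{lemma}
\begin{proof}
Let $G$ be the saturation of $F$ in $V$. For $I\subset\{1,\dots,r\}$ set $L_I:=\bigotimes_{i\in I}L_i$. The induced map $\det G\to\bigwedge^sV$ has components
\[p_I\in H^0\bigl(X,L_I\otimes(\det G)^{-1}\bigr),\qquad|I|=s .\]
As $G$ is a subbundle of $V$ outside a set of codimension at least two, some $p_I$ does not vanish identically on $S$. Whenever $p_I\neq0$, its divisor $P_I$ satisfies
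\begin{equation}\label{eq:minors}
0\le\alpha\cdot P_I\le sa-\deg G .
\end{equation}

Suppose first that $\varphi|_G\ne0$. Then, $\varphi(G)$ is a sheaf of rank one on $S$. Using \eqref{eq:minors}, we get
\[\deg F\le\deg(G\cap\ker\varphi)=\deg G-\sigma\le sa-\sigma .\]

Suppose now that $\varphi|_G=0$. Since $\deg F\le\deg G$, it suffices to rule out the inequality $\deg G>sa-\sigma$. If it holds, then $\alpha\cdot P_I<\sigma$ by \eqref{eq:minors}. As $H$ is very ample, for all $I$ with $p_I|_S\neq0$ it follows that
\begin{equation}\label{eq:mult}
\mult_x(p_I|_S)\le P_I\cdot S\cdot H=d\,H^2\cdot P_I<d\sigma/c\le N .
\end{equation}
Choose one such $I$, and a subset $J\subset I$ with $s-1$ elements. Where $G$ is a subbundle, contracting a local generator of $\det G$ with the coordinate functions indexed by $J$ produces a local section of $G$. Its $i$-th component is $\pm p_{J\cup\{i\}}$ for $i\notin J$, and zero for $i\in J$. This section is annihilated by $\varphi$, and therefore
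\[\sum_{i\notin J}\pm\, p_{J\cup\{i\}}|_S\cdot\varphi_i=0 .\]
At least one summand is non-zero. By \eqref{eq:mult}, if the summand with index $i$ is non-zero, its multiplicity at $x$ lies in the interval $[(i-1)N,\,iN)$. Hence, the non-zero summands have pairwise distinct multiplicities at $x$, and their sum cannot vanish. This contradiction proves the lemma.
\end{proof}

\begin{prop}[Stable sheaves with discriminant close to a negative square]\label{prop:square}
Fix an integer $r\ge2$, a line bundle $\Lambda$, a real number $\lambda>0$, and finitely many curves in $X$. Then, there exist a smooth surface $S\subset X$ containing none of these curves and a constant $C$ such that the following holds. For every $D\in\alpha^\perp$ and every real number $m\ge\max(1,\|D\|)$, there is a torsion-free sheaf $E$ of rank $r$ and determinant $\Lambda$ with these properties:
\begin{enumerate}
\item[(i)] We have $\mu(F)\le\mu(E)-\lambda$ for all $F\subset E$ with $0<\rk F<r$.
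\item[(ii)] We have $\|\Delta(E)+D^2\|\le Cm$ and $|\chi(E)|\le Cm^3$.
\item[(iii)] There is a morphism from $E$ to a line bundle $L$ with $\|c_1(L)\|\le Cm$ that is surjective outside $S$.
\item[(iv)] If $r\ge3$, then $E$ is locally free, and $E^\vee(qH)$ is globally generated for all $q\ge Cm$.
\end{enumerate}
\end{prop}
\begin{proof}
All constants below, including the implied ones, are independent of $D$ and $m$.

\subsubsection*{Step 1: choice of the line bundles and of the surface}
Fix line bundles $M_1,\dots,M_\rho$ whose classes form a basis of $N^1$. Write $D/\sqrt{2r}=\sum x_jM_j$, and set
\[L_1:=\bigotimes_j M_j^{\otimes\lfloor x_j\rfloor},\qquad L_2:=\Lambda\otimes L_1^{-1},\qquad L_i:=\cO_X\quad\text{for }3\le i\le r .\]
The class $L_1-D/\sqrt{2r}$ is bounded and $\alpha\cdot D=0$. Hence, there is a constant $a$ with $|\deg L_i|\le a$ for all $i$. The bundle $V:=\bigoplus L_i$ has determinant $\Lambda$, and
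\begin{equation}\label{eq:chV}
2r\ch_2(V)=D^2+O(m),\qquad\ch_3(V)=O(m^3).
\end{equation}
Choose a positive integer $k$ so large that $\sigma:=rk\,(\alpha\cdot H)\ge r(r-1)(2a+\lambda)$. Let $S$ be a general member of $|dH|$, where $d:=rk$, and choose $x\in S$ and $N$ as in Lemma~\ref{lem:pluecker}.

\subsubsection*{Step 2: the elementary transformation}
For some fixed $b$, the line bundles $M_j^{\pm1}(bH)$ and $\Lambda^{-1}(bH)$ are globally generated. Taking tensor products, we find a positive integer $\ell=O(m)$ such that all $L_i^{-1}((\ell-rN)H)$ are globally generated. Put $Q:=\cO_S(\ell H)$, and let $\mathfrak m\subset\cO_S$ be the ideal sheaf of $x$. Since $\mathfrak m(H)$ is globally generated, so are the sheaves
\[\mathfrak m^{(i-1)N}\otimes Q\otimes L_i^{-1},\qquad 1\le i\le r .\]
Let $\varphi_i$ be a general section of the $i$-th of these sheaves. Its multiplicity at $x$ is exactly $(i-1)N$. In particular, $\varphi_1(x)\neq0$, and away from $x$ the sections move in base point free linear systems. Consequently, the common zero scheme $W\subset S$ of the $\varphi_i$ is empty if $r\ge3$. If $r=2$, it is finite of length $(\ell H-L_1)\cdot(\ell H-L_2)\cdot S=O(m^2)$. We define $E_0$ by the exact sequence
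\begin{equation}\label{eq:transformation}
0\to E_0\to V\xrightarrow{\ \varphi\ }\mathscr I_{W/S}\otimes Q\to0,
\end{equation}
and we set $E:=E_0(kH)$. Then, $\det E\cong\Lambda(-S+rkH)\cong\Lambda$.

\subsubsection*{Step 3: verification of the properties}
We have $\mu(E_0)\ge-a-\sigma/r$. By Lemma~\ref{lem:pluecker}, a subsheaf $F\subset E_0$ of intermediate rank has slope at most $a-\sigma/(r-1)$. Thus,
\[\mu(F)-\mu(E_0)\le2a-\frac{\sigma}{r(r-1)}\le-\lambda,\]
which gives (i).

As a sheaf on $X$, $Q$ has Chern character $e^{\ell H}(1-e^{-S})$. Its components of degree two and three are $O(m)$ and $O(m^2)$, respectively. Since $c_1(E_0)$ is fixed, \eqref{eq:chV} and \eqref{eq:transformation} give $\Delta(E)=\Delta(E_0)=-D^2+O(m)$, and Riemann--Roch gives $\chi(E)=O(m^3)$. This is (ii). For (iii), take the projection $E\subset V(kH)\to L_1(kH)$.

Finally, let $r\ge3$. Then, $\varphi$ is a surjection onto a sheaf of projective dimension one, so $E_0$ is locally free. Dualising \eqref{eq:transformation} and twisting yields
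\[0\to V^\vee(qH)\to E_0^\vee(qH)\to\cO_S\bigl((q+d-\ell)H\bigr)\to0 .\]
If $q/m$ exceeds a suitable constant, the outer terms are globally generated, and $H^1(X,V^\vee(qH))=0$ by Kodaira vanishing. The middle term is then globally generated as well, which implies (iv).
\end{proof}

\subsection{Curves of large arithmetic genus}\label{subsect:curves}
A class near the boundary of $\NE(X)$ may be representable only with the help of high multiples of rigid curves. We first check that these multiples contribute little to the Euler characteristic.

\begin{lemma}[Multiple structures on a fixed curve]\label{lem:thick}
Let $\Gamma\subset X$ be an integral curve. There is a constant $C$ such that for every $n\ge1$ some closed subscheme $Z$ with support $\Gamma$ and associated $1$-cycle $n\Gamma$ satisfies $\chi(\cO_Z)\le Cn^{3/2}$.
\end{lemma}
\begin{proof}
Let $\mathscr I$ be the ideal sheaf of $\Gamma$, and choose $b$ such that $\mathscr I(bH)$ is globally generated. At the generic point of $\Gamma$, the sheaf $\cO_X/\mathscr I^{k+1}$ has length $\binom{k+2}{2}$. Take $k\ge0$ minimal with $\binom{k+2}{2}\ge n$. Then, $k=O(n^{1/2})$, and $l:=\binom{k+2}{2}-n$ lies between $0$ and $k$.

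The $\cO_\Gamma$-module $\mathscr I^k/\mathscr I^{k+1}$ has rank $k+1$, and its twist by $kbH$ is globally generated. It therefore has a subsheaf isomorphic to $\cO_\Gamma(-kbH)^{\oplus l}$. Let $\cO_Z$ be the quotient of $\cO_X/\mathscr I^{k+1}$ by this subsheaf. It has generic length $n$, and
\[\chi(\cO_Z)=\chi(\cO_X)-\chi(\mathscr I^{k+1})+O(k^2).\]
For large $k$, the number $\chi(\mathscr I^{k+1})$ is the Euler characteristic of $\cO(k+1)$ on the blow-up of $X$ along $\mathscr I$, and hence a polynomial in $k$ of degree at most three. Thus, $\chi(\cO_Z)=O(n^{3/2})$.
\end{proof}

\begin{prop}[Representing big curve classes]\label{prop:curves}
Let $\cK'$ be a closed cone strictly contained in $\NE(X)$. There exist integral curves $\Gamma_1,\dots,\Gamma_p$ and $\delta>0$ with the following property. For every surface $S$ that contains none of the $\Gamma_j$, and for every $\beta\in\cK'\cap N_1(X)_\Z$ with $\|\beta\|\ge\delta^{-1}$, there is a one-dimensional closed subscheme $Z$ of class $\beta$ such that $Z\cap S$ is finite and $\chi(\cO_Z)\le-\delta\|\beta\|^2$.
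\end{prop}
\begin{proof}
Each interior point of $\NE(X)$ is an interior point of a cone spanned by finitely many curves. By compactness, we may choose distinct integral curves $\Gamma_1,\dots,\Gamma_p$ spanning a cone $\mathscr C$ that strictly contains $\cK'$. After adding further curves, their classes generate the lattice $N_1(X)_\Z$.

Each of the finitely many lattice points in $\sum_j[0,1]\Gamma_j$ is an integral combination of the $\Gamma_j$. Fix such expressions, let $-b$ be a lower bound for their coefficients, with $b$ a positive integer, and put $\beta_0:=b\sum\Gamma_j$. Splitting real coefficients into integral and fractional parts shows that every lattice point in $\beta_0+\mathscr C$ is a combination of the $\Gamma_j$ with non-negative integral coefficients.

For sufficiently small $\delta_1>0$ and all sufficiently large $\beta\in\cK'$, the class $\beta-tH^2-\beta_0$ with $t:=\lfloor\delta_1\|\beta\|\rfloor$ lies in $\mathscr C$. If $\beta$ is integral, we may thus write
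\[\beta=tH^2+\sum_jn_j\Gamma_j\qquad\text{with integers }0\le n_j\le H\cdot\beta .\]
Let $Z_0$ be the intersection of general members of $|H|$ and $|tH|$. This is a smooth irreducible curve, different from the $\Gamma_j$ and not contained in $S$. By adjunction, $\chi(\cO_{Z_0})=-\frac12t^2H^3+O(t)$. For $j\ge1$, let $Z_j$ be the subscheme with cycle $n_j\Gamma_j$ given by Lemma~\ref{lem:thick}, or the empty scheme if $n_j=0$.

Let $Z$ be the scheme-theoretic union of $Z_0,\dots,Z_p$. The natural map $\cO_Z\to\bigoplus_j\cO_{Z_j}$ is injective, and its cokernel has finite length. Hence, $Z$ has class $\beta$, and
\[\chi(\cO_Z)\le\sum_j\chi(\cO_{Z_j})\le-\tfrac12t^2H^3+O\bigl(\|\beta\|^{3/2}\bigr).\]
This implies the claim.
\end{proof}

\subsection{Conclusion of the proof}
\begin{proof}[Proof of part (3) of the Main Theorem]
By Proposition~\ref{prop:cone}(ii), for every unit vector $u\in\cK$ there is a class $D\in\alpha^\perp$ with $u+D^2\in\operatorname{int}\NE(X)$. The same $D$ works for all vectors near $u$. By compactness, there are a finite set $\mathscr F\subset\alpha^\perp$ and a compact set $K\subset\operatorname{int}\NE(X)$ such that for every unit vector $u\in\cK$ we have $u+D^2\in K$ for some $D\in\mathscr F$. Let $K'$ be a compact neighbourhood of $K$ in $\operatorname{int}\NE(X)$, and let $\cK':=\R^{\geq0}\cdot K'$. Note that $0\notin K'$.

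We apply Proposition~\ref{prop:curves} to $\cK'$. Afterwards, we apply Proposition~\ref{prop:square} with $\lambda=1$ and with the curves $\Gamma_j$ just obtained. This fixes a surface $S$. In what follows, constants depend on these choices, but not on $c_2$ and $\chi$.

Given $c_2$ with $0\neq\Delta\in\cK$, set $m:=\|\Delta\|^{1/2}$, and choose $D\in\mathscr F$ such that $m^{-2}\Delta+D^2\in K$. Applied to $mD$, Proposition~\ref{prop:square} yields a stable sheaf $E_1$ of rank $r$ and determinant $\Lambda$ with
\[\Delta(E_1)=-m^2D^2+O(m),\qquad\chi(E_1)=O(m^3),\]
together with a morphism $E_1\to L$ that is surjective outside $S$, where $c_1(L)=O(m)$. The class $\beta:=c_2-c_2(E_1)$ is integral, and
\[\frac{2r}{m^2}\,\beta=\frac{\Delta-\Delta(E_1)}{m^2}=m^{-2}\Delta+D^2+O(m^{-1}).\]
For large $m$, this lies in $K'$. Hence, $\beta\in\cK'$, and $\|\beta\|$ is bounded above and below by positive multiples of $m^2$. Let $Z$ be the subscheme of class $\beta$ provided by Proposition~\ref{prop:curves}.

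Let $T$ be the image, and $E_2$ the kernel, of the composition $E_1\to L\to L\otimes\cO_Z$. The cokernel is supported on the finite set $Z\cap S$. Therefore, $T$ has class $\beta$, and
\[\chi(T)\le\chi(L\otimes\cO_Z)=\chi(\cO_Z)+L\cdot\beta\le-\delta\|\beta\|^2+O(m^3).\]
It follows that $c_2(E_2)=c_2(E_1)+\beta=c_2$. Moreover, there is a constant $\varepsilon>0$ such that, whenever $m^2\ge\varepsilon^{-1}$, all the preceding steps apply and
\[\chi(E_2)=\chi(E_1)-\chi(T)\ge\varepsilon m^4=\varepsilon\|\Delta\|^2\ge\chi .\]

Replacing a torsion-free sheaf by the kernel of a surjection onto the structure sheaf of a point lowers its Euler characteristic by one, and leaves $c_2$ unchanged. After $\chi(E_2)-\chi$ such steps we arrive at a subsheaf $E\subset E_2$ with $c_2(E)=c_2$ and $\chi(E)=\chi$. It agrees with $E_1$ outside a set of codimension two, and so it is stable of rank $r$ and determinant $\Lambda$.
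\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inequalities}]
Theorem~\ref{thm:bogomolov} shows that (iii) implies (i), and (i) obviously implies (ii). If (iii) fails, then $B$ is negative at some point of $\cD_\alpha$, and hence at some interior point. Choose a closed cone $\cK$ with non-empty interior, strictly contained in $\cD_\alpha$, such that $B$ is negative on $\cK\setminus\{0\}$. This cone contains points of arbitrarily large norm in the coset $2rN_1(X)_\Z-(r-1)\Lambda^2$. By part (3) of the Main Theorem, (ii) fails.
\end{proof}

\section{Vector bundles}\label{sect:bundles}
The transformation along $Z$ in the preceding proof creates singularities. In Section~\ref{subsect:bundles} we replace it by a transformation along surfaces, and in Section~\ref{subsect:flop} we show that singularities cannot always be avoided.

\subsection{Existence of stable vector bundles}\label{subsect:bundles}
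For a line bundle $A$ on a prime divisor $\iota\colon S\hookrightarrow X$ we abbreviate $[A]:=\iota_*c_1(A)\in N_1(X)_\Z$. Writing $A$ as a difference of effective Cartier divisors on $S$, one sees that
\begin{equation}\label{eq:ch2}
\ch_2(\iota_*A)=\ch_2(\cO_S)+[A].
\end{equation}

\begin{lemma}[A surface carrying all curve classes]\label{lem:surface}
There is a smooth surface $S_0\in|k_0H|$, for some $k_0>0$, such that the map $\Pic(S_0)\to N_1(X)_\Z$ is surjective.
\end{lemma}
\begin{proof}
The class of an integral curve is the second Chern class of its ideal sheaf. Using a finite locally free resolution, and twisting its terms by a multiple of $H$, we can write this class as an integral combination of second Chern classes of globally generated vector bundles and of products of divisor classes. The latter are integral combinations of classes $c_2(A\oplus A')$ with $A$ and $A'$ very ample. Thus, $N_1(X)_\Z$ is generated by the second Chern classes of finitely many globally generated bundles.

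Each of these classes is represented by the preimage of a Schubert variety of codimension two under a morphism to a Grassmannian. The singular locus of this Schubert variety has codimension at least six in the Grassmannian. By Kleiman's transversality theorem \cite{Kle74}, general translates give pairwise disjoint smooth curves in $X$. Their union is a smooth subscheme of dimension less than $\frac12\dim X$, and so it lies on a smooth member of $|k_0H|$ for large $k_0$, see \cite{KA79}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bundles}]
Write $\Delta=2rc_2-(r-1)\Lambda^2$. By compactness, it suffices to treat those $c_2$ for which $\Delta/\|\Delta\|$ is close to a fixed unit vector $\gamma-D^2$, where $\gamma\in\operatorname{int}\cM(X)$ and $D\in\alpha^\perp$.

\subsubsection*{Step 1: choice of the surfaces}
Let $S_0$ be as in Lemma~\ref{lem:surface}. By the Hodge Index Theorem, multiplication by $S_0$ is an isomorphism from $N^1$ to $N_1$. Hence, $H\cdot S_0$ is an interior point of a cone spanned by finitely many classes $A\cdot S_0$ with $A$ very ample. For small $\delta>0$, the class $\gamma-\delta H\cdot S_0$ lies in $\cM(X)$, and by Carath\'eodory's theorem it is a non-negative combination of at most $\rho$ generators of this cone.

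We therefore find distinct prime divisors $S_0,\dots,S_p$ with $p\le\rho$, and finitely many globally generated line bundles $A_\nu$, each living on one of these divisors, such that $\gamma$ is an interior point of the cone $\mathscr C$ spanned by the $[A_\nu]$. Choose a finite set $\mathscr P\subset\Pic(S_0)$ whose image contains all lattice points of $\sum_\nu[0,1][A_\nu]$, and an integer $b\ge0$ such that $P(bH)$ is globally generated for all $P\in\mathscr P$. Then, every lattice point $\beta\in\mathscr C$ can be written as
\begin{equation}\label{eq:beta}
\beta=\sum_{j=0}^p[P_j],\qquad P_j\in\Pic(S_j),\quad P_j(bH)\text{ globally generated}.
\end{equation}
Indeed, write $\beta=\sum y_\nu[A_\nu]$ with $y_\nu\geq0$. On each $S_j$ take the tensor product of those $A_\nu^{\otimes\lfloor y_\nu\rfloor}$ that live on $S_j$, and represent the remainder by an element of $\mathscr P$.

\subsubsection*{Step 2: adjusting the second Chern class}
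Put $R:=S_0+\dots+S_p$ and $m:=\|\Delta\|^{1/2}$. We apply Proposition~\ref{prop:square} to the class $mD$, with determinant $\Lambda(R)$ and with $\lambda=\alpha\cdot R$. Since $r\ge3$, we obtain a vector bundle $E_1$ with $\Delta(E_1)=-m^2D^2+O(m)$ and an integer $q=O(m)$ such that $E_1^\vee(qH)$ is globally generated.

Given line bundles $P_j$ on $S_j$, set $Q_j:=P_j((q+b)H)$. In the Grothendieck group of $X$, the difference of $E_1$ and $\bigoplus Q_j$ has rank $r$ and determinant $\Lambda$. By \eqref{eq:ch2}, its second Chern class equals $c'+\sum[P_j]$, where $c'\in N_1(X)_\Z$ is independent of the $P_j$ and satisfies $2rc'=-m^2D^2+O(m)$. For $\beta:=c_2-c'$ we get
\[\frac{2r}{m^2}\,\beta=\frac{\Delta}{\|\Delta\|}+D^2+O(m^{-1}).\]
For large $m$ this is close to $\gamma$, so that $\beta\in\mathscr C$. We now choose the $P_j$ as in \eqref{eq:beta}.

\subsubsection*{Step 3: the elementary transformation}
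Each $E_1^\vee\otimes Q_j$ is globally generated on $S_j$. Consider a point that lies on exactly $e\ge1$ of the divisors. The morphisms $E_1\to\bigoplus Q_j$ that fail to be surjective at this point form a subset of codimension $r-e+1$ in the space of all morphisms. For $e=1$, this codimension is at least three, and the points in question form a set of dimension two. For $2\le e\le\rho+1$, the codimension is at least two, and the points form a set of dimension at most one. Hence, a general morphism is surjective.

Its kernel $E$ is locally free, because $\bigoplus Q_j$ has projective dimension one. By Step 2, it has the required invariants. Finally, every subsheaf $F\subset E$ of intermediate rank satisfies
\[\mu(F)\le\mu(E_1)-\alpha\cdot R<\mu(E_1)-\frac{\alpha\cdot R}{r}=\mu(E),\]
so $E$ is stable.

\subsubsection*{Step 4: Fano threefolds}
Let $X$ be Fano. In view of Proposition~\ref{prop:cone}(ii), it remains to prove that $\cM(X)=\NE(X)$. By Mori's results \cite{Mor82}, the cone $\NE(X)$ is spanned by finitely many extremal rays, and the contraction $f$ of each of them is divisorial or of fibre type. In either case, there is a prime divisor $S$ with $\dim f(S)\le1$. If $f(S)$ is a point, set $A:=\cO_S(H)$. If $f(S)$ is a curve, let $A$ be the pullback to $S$ of a very ample line bundle on $f(S)$. Then, $[A]$ is a non-zero element of $\cM(X)$ on the given ray.
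\end{proof}

\subsection{Obstructions arising from flops}\label{subsect:flop}
The Chern classes of a vector bundle are compatible with pullback to birational models of $X$. This leads to inequalities that are not on the list of Corollary~\ref{cor:inequalities}.

\begin{prop}[Moduli spaces without vector bundles]\label{prop:flop}
Let $X\dashrightarrow X^+$ be a birational map of smooth projective threefolds that is an isomorphism in codimension one, and denote the strict transform of divisor classes by $x\mapsto x^+$. Let $B\in N^1$ be a class such that $B^+$ is ample, and define $\alpha\in N_1$ by $\alpha\cdot x:=(B^+)^2\cdot x^+$. Then, $\alpha$ is a polarisation on $X$, and every $\alpha$-semistable vector bundle $E$ on $X$ satisfies $\Delta(E)\cdot B\ge0$.

In particular, if $B$ is not nef, then $\{\gamma\in\operatorname{int}\NE(X)\mid B\cdot\gamma<0\}$ is a non-empty open subcone of $\cD_\alpha$ that contains no discriminant of an $\alpha$-semistable vector bundle.
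\end{prop}
\begin{proof}
Strict transform identifies the pseudoeffective cones of $X$ and $X^+$. Hence, $\alpha$ is positive on all non-zero pseudoeffective classes, and so it is a polarisation.

Choose a smooth projective threefold $Y$ with birational morphisms $\pi\colon Y\to X$ and $\pi^+\colon Y\to X^+$ resolving the given map. The class $B':=(\pi^+)^*B^+$ is nef with $(B')^3>0$, and $\alpha':=(B')^2$ is movable. Since $\pi$ and $\pi^+$ have the same exceptional divisors, we have $\pi_*B'=B$, and $\alpha'\cdot y=\alpha\cdot\pi_*y$ for all divisor classes $y$ on $Y$.

For every subsheaf $F\subset\pi^*E$, the direct image $\pi_*F\subset E$ has the same rank and has first Chern class $\pi_*c_1(F)$. Thus, $\pi^*E$ is $\alpha'$-semistable. By \eqref{eq:hodge}, the pair $(\alpha',B')$ fulfils the hypothesis of Theorem~\ref{thm:bogomolov} on $Y$. We conclude that
\[0\le\Delta(\pi^*E)\cdot B'=\pi^*\Delta(E)\cdot B'=\Delta(E)\cdot B .\qedhere\]
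\end{proof}

The two small resolutions of a quadric threefold with one node provide an example in which $B$ is not nef. For every $r\ge2$, the Main Theorem then produces non-empty moduli spaces with arbitrarily large discriminant that contain no locally free sheaf.

\section{Examples}\label{sect:examples}
\begin{ex}[A quadratic Bogomolov inequality]\label{ex:product}
Let $X=\PP^1\times\PP^1\times\PP^1$, and let $F_1,F_2,F_3$ be the classes of the fibres of the three projections. A polarisation $\alpha$ is given by three positive numbers $a_i=\alpha\cdot F_i$. On $N_1$ we use the coordinates $u_i:=(\Delta\cdot F_i)/a_i$. The elements of $\alpha^\perp$ are the classes $D=\sum(y_i/a_i)F_i$ with $y_1+y_2+y_3=0$, and $-D^2$ has coordinates
\[-\frac{2}{a_1a_2a_3}\,(y_2y_3,\ y_1y_3,\ y_1y_2).\]
These points sweep out the boundary of the round cone
\begin{equation}\label{eq:round}
u_1+u_2+u_3\ge0,\qquad u_1u_2+u_1u_3+u_2u_3\ge0 .
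\end{equation}
This cone contains the positive octant $\NE(X)$, and hence it equals $\cD_\alpha$. The first inequality in \eqref{eq:round} is the classical one of Bogomolov. It holds on the ray through $(1,1,-1)$, and yet no semistable sheaf has a non-zero discriminant on this ray. On the other hand, the ray through $(3,3,-1)$ is not pseudoeffective, but it lies in the interior of $\cD_\alpha$. By Theorem~\ref{thm:bundles}, in each rank $r\ge5$ all large discriminants in a small cone around it belong to stable vector bundles.
\end{ex}

\begin{ex}[Failure in dimension four]\label{ex:quadric}
On the Grassmannian of lines in $\PP^3$, the dual of the tautological subbundle is stable of rank two, with $c_1=\sigma_1$ and $c_2=\sigma_{1,1}$. Its discriminant is
\[4\sigma_{1,1}-\sigma_1^2=3\sigma_{1,1}-\sigma_2 .\]
This class has intersection number $-1$ with the nef class $\sigma_2$, and therefore it is not pseudoeffective. As the Picard number is one, there is no non-zero divisor class of degree zero. Thus, part (2) of the Main Theorem does not carry over to fourfolds.
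\end{ex}

\begin{thebibliography}{BDPP13}

\bibitem[Bog79]{Bog79} F.~A. Bogomolov, \emph{Holomorphic tensors and vector bundles on projective varieties}, Math. USSR Izv. \textbf{13} (1979), 499--555.

\bibitem[BDPP13]{BDPP} S.~Boucksom, J.-P. Demailly, M.~P\u{a}un, and T.~Peternell, \emph{The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension}, J. Algebraic Geom. \textbf{22} (2013), 201--248.

\bibitem[CP11]{CP11} F.~Campana and T.~Peternell, \emph{Geometric stability of the cotangent bundle and the universal cover of a projective manifold}, with an appendix by M.~Toma, Bull. Soc. Math. France \textbf{139} (2011), 41--74.

\bibitem[Din41]{Din41} L.~L. Dines, \emph{On the mapping of quadratic forms}, Bull. Amer. Math. Soc. \textbf{47} (1941), 494--498.

\bibitem[DRY06]{DRY06} M.~R. Douglas, R.~Reinbacher, and S.-T. Yau, \emph{Branes, bundles and attractors: Bogomolov and beyond}, preprint arXiv:math/0604597, 2006.

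\bibitem[Gie88]{Gie88} D.~Gieseker, \emph{A construction of stable bundles on an algebraic surface}, J. Differential Geom. \textbf{27} (1988), 137--154.

\bibitem[GKP16]{GKP16} D.~Greb, S.~Kebekus, and T.~Peternell, \emph{Movable curves and semistable sheaves}, Int. Math. Res. Not. IMRN (2016), no.~2, 536--570.

\bibitem[GT17]{GT17} D.~Greb and M.~Toma, \emph{Compact moduli spaces for slope-semistable sheaves}, Algebr. Geom. \textbf{4} (2017), 40--78.

\bibitem[Har80]{Har80} R.~Hartshorne, \emph{Stable reflexive sheaves}, Math. Ann. \textbf{254} (1980), 121--176.

\bibitem[HL10]{HL} D.~Huybrechts and M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, second ed., Cambridge University Press, 2010.

\bibitem[Kle74]{Kle74} S.~L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. \textbf{28} (1974), 287--297.

\bibitem[KA79]{KA79} S.~L. Kleiman and A.~B. Altman, \emph{Bertini theorems for hypersurface sections containing a subscheme}, Comm. Algebra \textbf{7} (1979), 775--790.

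\bibitem[Lan04]{Lan04} A.~Langer, \emph{Semistable sheaves in positive characteristic}, Ann. of Math. (2) \textbf{159} (2004), 251--276.

\bibitem[Lan22]{Lan22} A.~Langer, \emph{On boundedness of semistable sheaves}, Doc. Math. \textbf{27} (2022), 1--16.

\bibitem[Lan26]{Lan26} A.~Langer, \emph{Intersection theory and Chern classes on normal varieties II}, preprint arXiv:2611.21118, 2026.

\bibitem[Mar78]{Mar78} M.~Maruyama, \emph{Moduli of stable sheaves, II}, J. Math. Kyoto Univ. \textbf{18} (1978), 557--614.

\bibitem[MR85]{MR85} R.~M. Mir\'o-Roig, \emph{Gaps in Chern classes of rank 2 stable reflexive sheaves}, Math. Ann. \textbf{270} (1985), 317--323.

\bibitem[Miy87]{Miy87} Y.~Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, Algebraic geometry, Sendai, 1985, Adv. Stud. Pure Math., vol.~10, North-Holland, 1987, pp.~449--476.

\bibitem[Mor82]{Mor82} S.~Mori, \emph{Threefolds whose canonical bundles are not numerically effective}, Ann. of Math. (2) \textbf{116} (1982), 133--176.

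\bibitem[PRT25]{PRT25} M.~Pavel, J.~Ross, and M.~Toma, \emph{Generalized Bogomolov inequalities}, preprint, 2025.

\bibitem[Tau84]{Tau84} C.~H. Taubes, \emph{Self-dual connections on 4-manifolds with indefinite intersection matrix}, J. Differential Geom. \textbf{19} (1984), 517--560.

\end{thebibliography}

\end{document}
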